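\documentclass[twoside]{article}
\usepackage[round]{natbib}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\operatorname{\mathbf{E}}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}

\title{The Optimal Approximation Factor for\\ Agnostic Learning of Quantum States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider learning a quantum state with a model of $M$ hypotheses, none of
which need be correct. Let $\OPT$ be the trace distance from the true state to
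the model. Existing dimension-free methods guarantee error
$3\,\OPT+\varepsilon$. We show that a learner whose output may leave the model
attains $2\,\OPT+\varepsilon$ from $\tilde O(\varepsilon^{-4})\log M$ copies,
in every dimension. Both the factor $2$ and the dependence on $M$ are optimal.
For any fixed factor above $2$, $\tilde O(\varepsilon^{-2})\log M$ copies
suffice, which is optimal up to logarithms of $1/\varepsilon$. The proof rests
on a dimension-free Helly theorem for trace-distance balls and on a gentle
measurement that solves min--max--min problems over observables.
\end{abstract}

\section{INTRODUCTION}

A state prepared in a laboratory seldom belongs to the model that is used to
describe it. A learning method should therefore come with a guarantee relative
to $\OPT$, the distance from the truth to the best of the $M$ hypotheses in the
model. The usual form of such a guarantee is an error of at most
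$C\cdot\OPT+\varepsilon$. More data reduce $\varepsilon$ but not the first
term, so the \emph{approximation factor} $C$ determines how much
misspecification one can tolerate.

For probability distributions the best factor is known. The minimum distance
estimator of \citet{Yat85} attains $C=3$ from $O(\varepsilon^{-2}\log M)$
samples. \citet{BKM19} showed that $3$ is optimal for \emph{proper} learners,
which return one of the hypotheses, and that improper learners can attain
$C=2$. No smaller factor is possible with a sample size independent of the
domain \citep{CDSS14}. The sample size for $C=2$ was made nearly optimal by
\citet{BBEKM21}, and optimal by \citet{KST26} and \citet{AAC26}.

Much less is known for quantum states, where measuring the data disturbs them.
\citet{BO24} introduced quantum hypothesis selection and obtained $C=3.01$ from
about $\varepsilon^{-2}\log^3M$ copies. They also reduced the problem to shadow
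tomography, so that the recent protocols of \citet{JHL26} and \citet{GPSTW26}
give $C=3$ from $O(\varepsilon^{-2}\log^2M)$ copies. The cost of lowering the
factor, in their case to $1$, is among the open questions of
\citet[Question~14]{AA24}. We know of no earlier dimension-free result below
$3$. The classical methods with $C=2$ and logarithmic sample size are adaptive.
Simulating each round by shadow tomography would multiply the $\log^2M$ cost of
one call by a number of rounds that itself grows with $\log M$.

This leaves three questions. (1) What is the smallest factor that can be
attained from $O(\log M)$ copies, whatever the dimension? (2) Can one go below
$3$ and keep a rate close to $\varepsilon^{-2}\log M$? (3) Is adaptivity
needed, or does a fixed and reasonably small family of tests carry enough
information?

We show (a) that the answer to the first question is $2$, and (b) that every
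fixed factor above $2$ is attained at the rate $\varepsilon^{-2}\log M$, up to
logarithms of $1/\varepsilon$. The main ingredient is (c) a Helly theorem: if
every few of a family of trace-distance balls share a state, then all of them
nearly do, where `few' depends neither on the dimension nor on the size of the
family. It implies (d) that, at fixed accuracy, polynomially many tests chosen
in advance are enough. Estimating all of these tests by known methods would
again cost $\log^2M$ copies. We avoid this by means of (e) a measurement that
solves a min--max--min problem over $K$ observables from
$O(\varepsilon^{-2}\log K)$ copies. At the factor $2$ itself our bound is of
order $\varepsilon^{-4}$, and we do not know whether this exponent is
necessary.

Section~\ref{sec:setting} fixes notation, illustrates the geometric
difficulties and recalls the lower bounds. Section~\ref{sec:results} states the
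results and Section~\ref{sec:algorithms} describes the two algorithms behind
them. The proofs are collected in Appendix~\ref{app:proofs}.

\section{THE SETTING}\label{sec:setting}

A \emph{state} is a positive semidefinite $d\times d$ matrix of trace one, and
a \emph{test} is a matrix $F$ with $0\le F\le I$. A Hermitian matrix $X$ has
positive and negative parts $X_+$ and $X_-$, and $\tr X_+=\max_F\tr FX$, where
$F$ ranges over tests. We write $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|$
for the trace, Frobenius and operator norms. The \emph{trace distance} between
two states is
\[
\Delta(\sigma,\rho)=\tfrac12\|\sigma-\rho\|_1=\tr(\sigma-\rho)_+ ,
\]
and $B(\sigma,r)$ is the set of states within distance $r$ of $\sigma$.

A \emph{model} is a known list of states $\sigma_1,\dots,\sigma_M$, with
$M\ge2$. A \emph{learner} performs an arbitrary joint measurement on $n$ copies
of an unknown state $\rho$ and outputs a classical description of a state
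$\hat\rho$. It \emph{attains the factor $C$}, with accuracy $\varepsilon$ and
confidence $1-\delta$, if for every $\rho$, with probability at least
$1-\delta$,
\[
\Delta(\hat\rho,\rho)\le C\cdot\OPT+\varepsilon,
\qquad \OPT=\min_i\Delta(\sigma_i,\rho).
\]
All implicit constants in this paper are absolute.

We follow \citet{BKM19} in aiming at a state that is about as close to
\emph{every} hypothesis as $\rho$ is; the triangle inequality then gives the
factor $2$. Thus we seek an approximate common point of $M$ balls whose radii
we do not know.

\subsection{Two Geometric Obstacles}

\begin{example}\label{ex:basic}
First let the $\sigma_i$ be mutually orthogonal pure states. Any $s$ of the
balls $B(\sigma_i,1-1/s)$ contain the average of their centers, but every state
is at distance at least $1-1/M$ from some $\sigma_i$. So comparing hypotheses in
pairs says little about a common point, and the number of balls examined
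together has to grow with the desired accuracy.

Next let $0<r<1$ and $\sigma_i=|\psi_i\rangle\langle\psi_i|$, where
$|\psi_i\rangle=\sqrt{1-r^2}\,|0\rangle+r|i\rangle$. All the balls
$B(\sigma_i,r)$ contain $\tau=|0\rangle\langle0|$. Exponential weights can
compete with $\tau$ at a price equal to its relative entropy with respect to
the prior. For the prior $I/d$ this price is $\log d$. For a mixture of
hypotheses it is infinite, because $|0\rangle$ is not in the span of the
$|\psi_i\rangle$. However, $|0\rangle$ has squared distance only
$r^2/(r^2+k(1-r^2))$ from the span of any $k$ of them. A prior made from a few
hypotheses therefore works once $\tau$ is replaced by a projection of itself.
Lemma~\ref{lem:compress} does this for arbitrary mixed states.
\end{example}

\subsection{What Cannot Be Improved}\label{sec:lower}

Classical lower bounds apply to our problem. Indeed, if $\rho$ is diagonal then
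nothing is lost by measuring each copy in the standard basis, and deleting the
off-diagonal entries of $\hat\rho$ does not increase its error.
\citet{CDSS14} show that for every $C<2$ there is an accuracy at which no
sample size independent of $d$ attains the factor $C$, already for $M=2$; see
also \citet[Section~1.7]{BKM19}. Moreover, the standard Fano argument gives
models with $d=O(\log M)$ that require $\Omega(\varepsilon^{-2}\log M)$
samples for small $\varepsilon$, even when $\OPT=0$. We use these two facts
only to assess our upper bounds.

\section{LEARNING WITH FACTOR TWO}\label{sec:results}

We state the main theorem first, and then the geometric and the quantum result
from which it follows.

\begin{theorem}\label{thm:main}
Let $\gamma\in(0,1]$ and $\varepsilon,\delta\in(0,1/2]$. For every model, in
every dimension, there is a learner that uses
\begin{equation}\label{eq:n}
n=O\!\left(\frac{1}{\gamma^2\varepsilon^2}\,\log\frac1{\gamma\varepsilon}\,
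\log\frac{M}{\varepsilon\delta}\,\log\frac1\delta\right)
\end{equation}
copies and, for every $\rho$, with probability at least $1-\delta$ outputs a
state $\hat\rho$ such that
\begin{equation}\label{eq:all}
\Delta(\sigma_i,\hat\rho)\le(1+\gamma)\,\Delta(\sigma_i,\rho)+\varepsilon
\qquad\text{for all } i .
\end{equation}
In particular, (i) the factor $2+\gamma$ is attained with \eqref{eq:n} copies,
and (ii) the factor $2$ is attained with
$O\bigl(\varepsilon^{-4}\log\frac1\varepsilon\,\log\frac M{\varepsilon\delta}\,
\log\frac1\delta\bigr)$ copies.
\end{theorem}

By Section~\ref{sec:lower}, part (ii) has the best possible factor and the best
possible dependence on $M$. For fixed $\gamma$ and $\delta$, part (i) is within
a factor $O(\log^2(1/\varepsilon))$ of the lower bound for a correctly
specified model. The theorem extends to infinite models through their metric
entropy.

\begin{corollary}\label{cor:net}
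Let $\mathcal M$ be a set of states that is covered by $M$ balls of radius
$\varepsilon$. With \eqref{eq:n} copies one obtains, with probability at least
$1-\delta$, a state $\hat\rho$ with
$\Delta(\hat\rho,\rho)\le(2+\gamma)\inf_{\sigma\in\mathcal M}
\Delta(\sigma,\rho)+4\varepsilon$.
\end{corollary}

\paragraph{A Helly Theorem for States}
For $\alpha\in(0,1/2]$ and $\beta\in(0,1/4]$, let $T$ be the smallest positive
integer such that
\begin{equation}\label{eq:T}
4\sqrt{2D/T}\le\beta,\qquad\text{where } D=\log\bigl(c^2(2T+5)\bigr),
\quad c=4/\alpha .
\end{equation}
Then $T=O(\beta^{-2}\log(1/(\alpha\beta)))$.

\begin{theorem}\label{thm:helly}
Let $r_1,\dots,r_M\ge0$ and $r=\min_i r_i$. Suppose that any $2T+1$ or fewer of
the balls $B(\sigma_i,r_i)$ have a common point. Then there is a state $z$ with
\[
\Delta(\sigma_i,z)\le r_i+4\beta r+3\alpha\qquad\text{for all } i.
\]
Moreover, $z$ can be taken to be an output of the algorithm of
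Section~\ref{sec:gibbs} with $R=2(r+\alpha)$.
\end{theorem}

The last sentence says that $z$ is specified by $r$ and $O(T)$ indices. These
form a core-set in the sense of \citet{BC03}, who treat Euclidean balls. Helly
theorems without dimension go back to \citet{ABMT20}. \citet{Iva26} applies
such theorems to linear constraints on states by passing to a uniformly convex
Schatten norm, which brings the dimension back. Theorem~\ref{thm:helly} escapes
this because the centers of its balls have trace one and can serve as a prior.
Note also that the term $4\beta r$ scales with the smallest radius. This is why
$T$ in Theorem~\ref{thm:main} depends on $\varepsilon$ only logarithmically.

\paragraph{Finitely Many Tests and Candidates}
For a finite set $\cF$ of tests with $0\in\cF$, put
\[
W_i(\rho)=\max_{F\in\cF}\tr F(\sigma_i-\rho),\qquad\text{so that}\quad
0\le W_i(\rho)\le\Delta(\sigma_i,\rho).
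\]
As in \citet{BKM19}, duality provides tests that certify an empty intersection
of balls. By Theorem~\ref{thm:helly} we need them only for small subfamilies.

\begin{proposition}\label{prop:reduction}
Let $\alpha=\varepsilon/10$ and $\beta=\gamma/4$. There are a set $\cF\ni0$ of
tests and a set $\cZ$ of states, depending only on the model, $\gamma$ and
$\varepsilon$, with $\log(|\cF|\,|\cZ|)=O(T\log(M/\varepsilon))$ and the
following property. For every state $\rho$, some $z\in\cZ$ satisfies
\[
\Delta(\sigma_i,z)\le(1+\gamma)W_i(\rho)+\varepsilon/2\qquad\text{for all } i.
\]
\end{proposition}

\paragraph{Min--Max--Min Selection}
It remains to find a candidate $z$ such that for every $i$ some test shows that
$\rho$ is almost as far from $\sigma_i$ as $z$ is. The next theorem handles any
problem with this pattern of quantifiers.

\begin{theorem}\label{thm:select}
Let $\varepsilon,\delta\in(0,1/2]$. Let $O_{aib}$, for
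$(a,i,b)\in\cA\times\cI\times\cB$, be $K$ Hermitian matrices, each with its
spectrum in an interval of length $2$, and put
\[
v(a)=\max_{i\in\cI}\,\min_{b\in\cB}\,\tr\rho\,O_{aib}.
\]
There is a measurement on $O(\varepsilon^{-2}\log(K/\delta)\log(1/\delta))$
copies which, for every $\rho$ with $\min_a v(a)\le0$, returns with probability
at least $1-\delta$ an $a$ with $v(a)\le\varepsilon$.
\end{theorem}

The case $|\cI|=|\cB|=1$ is the threshold search problem of \citet{BO24}. A
single logarithm for such searches was obtained by \citet{COPW26}, who measure
damage by the number of excited copies, following \citet{Pic11}. We use the
same bookkeeping. Their measurements are functions of one averaged observable,
whereas ours combine many noncommuting ones, so the estimate for a single step
needs a different argument.

\section{ALGORITHMS}\label{sec:algorithms}

\subsection{Candidates from a Gibbs posterior}\label{sec:gibbs}

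For a Hermitian matrix $z$, define the loss
\[
\ell_i(z)=\tr(\sigma_i-z)_++\max\{\tr z_+-1,\,0\}.
\]
Define a state $\hat z$ by $\hat z=z_+/\tr z_+$ if $\tr z_+\ge1$, and by
$\hat z=z_++(1-\tr z_+)I/d$ otherwise. The loss $\ell_i$ is a maximum of affine
functions whose slopes are differences of two tests. Hence it is convex, it is
$1$-Lipschitz in trace norm, and at each point it has a subgradient of operator
norm at most $1$. We fix one such subgradient for each $i$ and $z$.

The algorithm uses no data. Its input consists of an index $o$, a number $R>0$,
a list $J$ of at most $T$ indices and a sequence $i_1,\dots,i_T$ of indices. It
works with block-diagonal states $\omega=\omega^+\oplus\omega^-\oplus\omega^0$
on $\mathbb C^d\oplus\mathbb C^d\oplus\mathbb C$, each of which encodes the
matrix
\[
z(\omega)=\sigma_o+2R\,(\omega^+-\omega^-).
\]
The prior is
\[
\omega_1=\frac{S_J\oplus S_J\oplus1}{2\tr S_J+1},\qquad
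S_J=\frac Id+\sigma_o+\sum_{j\in J}\sigma_j .
\]
For $t=1,\dots,T$, let $z_t=z(\omega_t)$, let $g_t$ be the subgradient of
$\ell_{i_t}$ at $z_t$, and put $L_t=g_t\oplus(-g_t)\oplus0$. The next iterate
is the Gibbs posterior
\[
\omega_{t+1}\propto\exp\Bigl(\log\omega_1-\eta\sum_{s\le t}L_s\Bigr),
\qquad \eta=\sqrt{2D/T}.
\]
The outputs are $\hat z_1,\dots,\hat z_T$. The update is the matrix
exponentiated gradient rule of \citet{TRW05}, which \citet{ACHKN18} applied to
quantum states with the prior $I/d$.

\subsection{Selection by a tempered measurement}\label{sec:search}

In the setting of Theorem~\ref{thm:select}, let $\xi=\varepsilon/2$ and
$\lambda=10^{-5}\xi$. On a batch of $n$ copies define the positive definite
operators
\begin{equation}\label{eq:U}
E_{aib}=\bigl(e^{-\lambda(O_{aib}-\xi/2)}\bigr)^{\otimes n},\qquad
U_a=\Bigl(\sum_i\Bigl(\sum_bE_{aib}\Bigr)^{-1}\Bigr)^{-1},\qquad
H_a=U_a^{1/4}.
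\end{equation}
The inner sum is a soft maximum and the harmonic sum is a soft minimum, so
$U_a$ plays the role of $e^{-n\lambda(v(a)-\xi/2)}$. The \emph{instrument for
$a$} has outcomes $0,1,2$ and Kraus operators
\[
V_{a,0}=(I+H_a^2)^{-1},\qquad V_{a,1}=\sqrt2\,H_aV_{a,0},\qquad
V_{a,2}=H_a^2V_{a,0}.
\]
These are Hermitian and their squares sum to $I$. A \emph{round} consists of
two steps.
\begin{enumerate}
\item \emph{Search.} Apply the instruments for all $a\in\cA$, in a fixed order,
to one batch. Stop at the first $a$ whose outcome is not $0$. If there is none,
the round ends.
\item \emph{Check.} On a fresh batch, apply the instrument for that $a$, built
from $O_{aib}-\xi$ in place of $O_{aib}$. Accept $a$ if the outcome is not $0$.
\end{enumerate}
We run at most $m=\lceil\log(2/\delta)\rceil$ rounds and return the first
accepted $a$.

The exponent $1/4$ matters for the analysis. Each copy changes $U_a$ by a
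factor of at most $e^{\pm\lambda}$ in the semidefinite order. Tempering by a
power below $1/2$ lets us turn this into a relative error of $O(\lambda)$ in
operator norm (Lemma~\ref{lem:stable}), and this controls the damage.

\section{FUTURE WORK}

We have shown that $2$ is the best factor attainable from logarithmically many
copies, and we have determined the copy complexity of every larger factor up to
logarithms of $1/\varepsilon$ and $1/\delta$. At the factor $2$ itself a gap
between $\varepsilon^{-4}$ and $\varepsilon^{-2}$ remains. Our union bound over
the tests of Proposition~\ref{prop:reduction} pays for all $2T+1$ indices, and
the first part of Example~\ref{ex:basic} shows that $T$ must grow as $\alpha$
and $\beta$ shrink. Closing the gap therefore seems to call for another
argument. Our results also concern copies only. The learner enumerates
$(M/\varepsilon)^{O(T)}$ candidates and tests, and it would be useful to know
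for which models an efficient version exists.

\begin{thebibliography}{99}

\bibitem[Aamand et~al.(2026)]{AAC26}
A.~Aamand, M.~Aliakbarpour, J.~Y. Chen, S.~Silwal, R.~Stevens and L.-Y. Zou.
A good way to find good hypotheses. arXiv:2612.03066, 2026.

\bibitem[Aaronson et~al.(2018)]{ACHKN18}
S.~Aaronson, X.~Chen, E.~Hazan, S.~Kale and A.~Nayak.
Online learning of quantum states. In \emph{NeurIPS}, 2018.

\bibitem[Adiprasito et~al.(2020)]{ABMT20}
K.~Adiprasito, I.~B\'ar\'any, N.~H. Mustafa and T.~Terpai.
Theorems of Carath\'eodory, Helly, and Tverberg without dimension.
\emph{Discrete \& Computational Geometry}, 64, 2020.

\bibitem[Anshu and Arunachalam(2024)]{AA24}
A.~Anshu and S.~Arunachalam.
A survey on the complexity of learning quantum states.
\emph{Nature Reviews Physics}, 6, 2024. Numbering as in arXiv:2305.20069.

\bibitem[B\u{a}descu and O'Donnell(2024)]{BO24}
C.~B\u{a}descu and R.~O'Donnell.
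Improved quantum data analysis. \emph{TheoretiCS}, 3, 2024.

\bibitem[B\u{a}doiu and Clarkson(2003)]{BC03}
M.~B\u{a}doiu and K.~L. Clarkson.
Smaller core-sets for balls. In \emph{SODA}, 2003.

\bibitem[Bousquet et~al.(2019)]{BKM19}
O.~Bousquet, D.~Kane and S.~Moran.
The optimal approximation factor in density estimation. In \emph{COLT}, 2019.

\bibitem[Bousquet et~al.(2021)]{BBEKM21}
O.~Bousquet, M.~Braverman, K.~Efremenko, G.~Kol and S.~Moran.
Statistically near-optimal hypothesis selection. In \emph{FOCS}, 2021.

\bibitem[Chan et~al.(2014)]{CDSS14}
S.-O. Chan, I.~Diakonikolas, R.~A. Servedio and X.~Sun.
Near-optimal density estimation in near-linear time using variable-width
histograms. In \emph{NeurIPS}, 2014.

\bibitem[Chen et~al.(2026)]{COPW26}
S.~Chen, R.~O'Donnell, A.~Pelecanos and J.~Wright.
Online shadow tomography matching the classical bounds. arXiv:2607.29686, 2026.

\bibitem[Datta and Renner(2009)]{DR09}
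N.~Datta and R.~Renner.
Smooth entropies and the quantum information spectrum.
\emph{IEEE Transactions on Information Theory}, 55, 2009.

\bibitem[Grewal et~al.(2026)]{GPSTW26}
S.~Grewal, A.~Pelecanos, J.~Spilecki, E.~Tang and J.~Wright.
Pretty good shadow tomography. arXiv:2610.06781, 2026.

\bibitem[Ivanov(2026)]{Iva26}
G.~Ivanov.
No-dimensional results of combinatorial convexity. Dimension strikes back.
arXiv:2602.20035, 2026.

\bibitem[Jeronimo et~al.(2026)]{JHL26}
F.~G. Jeronimo, Q.~Huang and L.~Liu.
Dimension-free polylogarithmic quantum shadow tomography.
arXiv:2608.06345, 2026.

\bibitem[Kale et~al.(2026)]{KST26}
S.~Kale, A.~Shaeiri and K.~Talwar.
Statistically optimal and near linear time hypothesis selection.
arXiv:2611.30003, 2026.

\bibitem[Pickl(2011)]{Pic11}
P.~Pickl.
A simple derivation of mean field limits for quantum systems.
\emph{Letters in Mathematical Physics}, 97, 2011.

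\bibitem[Tsuda et~al.(2005)]{TRW05}
K.~Tsuda, G.~R\"atsch and M.~K. Warmuth.
Matrix exponentiated gradient updates for on-line learning and Bregman
projection. \emph{Journal of Machine Learning Research}, 6, 2005.

\bibitem[Yatracos(1985)]{Yat85}
Y.~G. Yatracos.
Rates of convergence of minimum distance estimators and Kolmogorov's entropy.
\emph{Annals of Statistics}, 13, 1985.

\end{thebibliography}

\appendix

\section{OUTLINE}

\begin{itemize}
\item Appendix~\ref{app:helly} proves the Helly theorem.
\item Appendix~\ref{app:reduction} constructs the tests and the candidates.
\item Appendix~\ref{app:select} analyzes the measurement, and can be read
independently.
\item Appendix~\ref{app:main} combines these results.
\end{itemize}

\section{PROOFS}\label{app:proofs}

\subsection{Proof of Theorem~\ref{thm:helly}}\label{app:helly}

We use three elementary facts. The map $X\mapsto\tr X_+$ is monotone and
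$1$-Lipschitz in trace norm. If $0\le G\le I$, then $\tr(GXG)_+\le\tr X_+$,
since $GFG$ is a test whenever $F$ is. Finally, if $\|Y\|\le1$, then
\begin{equation}\label{eq:holder}
\|uYu^\dagger-wYw^\dagger\|_1\le(\|u\|_2+\|w\|_2)\,\|u-w\|_2 .
\end{equation}
Since $z_+\ge z$, the first fact gives, in both cases of the definition of
$\hat z$,
\begin{equation}\label{eq:round}
\Delta(\sigma_i,\hat z)\le\ell_i(z).
\end{equation}

The following regret bound is standard.

\begin{lemma}\label{lem:regret}
For every input of the algorithm of Section~\ref{sec:gibbs} and every
block-diagonal state $\omega\le e^D\omega_1$,
\[
\frac1T\sum_{t=1}^T\bigl(\ell_{i_t}(z_t)-\ell_{i_t}(z(\omega))\bigr)
\le2R\sqrt{2D/T}.
\]
\end{lemma}

\begin{proof}
Write $\KL(\omega\|\omega')=\tr\omega(\log\omega-\log\omega')$. Operator
monotonicity of the logarithm gives $\KL(\omega\|\omega_1)\le D$. By the
Golden--Thompson inequality and Hoeffding's lemma, with $\|L_t\|\le1$,
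\begin{align*}
\KL(\omega\|\omega_{t+1})-\KL(\omega\|\omega_t)
&=\eta\tr\omega L_t+\log\tr e^{\log\omega_t-\eta L_t}\\
&\le\eta\tr(\omega-\omega_t)L_t+\eta^2/2 .
\end{align*}
Summing over $t$ yields
$\sum_t\tr(\omega_t-\omega)L_t\le D/\eta+T\eta/2=\sqrt{2DT}$. By convexity,
$\ell_{i_t}(z_t)-\ell_{i_t}(z(\omega))\le\tr g_t(z_t-z(\omega))
=2R\tr(\omega_t-\omega)L_t$.
\end{proof}

The next lemma replaces a state $\tau$ by a matrix to which
Lemma~\ref{lem:regret} applies. Smoothing by a contraction is familiar from
\citet{DR09}. Here the smoothed matrix may be far from $\tau$, and the point is
that it stays close to the hypotheses. We obtain the contraction from a
Euclidean projection, which also supplies a potential function. We write
$(J,i)$ for the list $J$ with $i$ appended.

\begin{lemma}\label{lem:compress}
Fix $o$, $R>0$ and a state $\tau$ with $\Delta(\sigma_o,\tau)\le R$. To every
list $J$ one can assign a Hermitian matrix $\tau_J$ and a number
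$e(J)\in[0,1]$ such that:
\begin{enumerate}
\item[(i)] if $J$ has length at most $T$, then $\tau_J=z(\omega)$ for a
block-diagonal state $\omega\le e^D\omega_1$, where $\omega_1$ is the prior
built from $J$;
\item[(ii)] for every $i$ we have $e(J,i)\le e(J)$ and
\[
\ell_i(\tau_J)\le\Delta(\sigma_i,\tau)+\alpha+4R\sqrt{e(J)-e(J,i)} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X=\tau-\sigma_o$ and let $u_*=(2R)^{-1/2}\,[\,X_+^{1/2}\ \ X_-^{1/2}\,]$,
a $d\times2d$ matrix. Then $\|u_*\|_2\le1$ and $X=2R\,u_*Yu_*^\dagger$, where
$Y=I\oplus(-I)$. The set
\[
\cK_J=\{u:\ uu^\dagger\le c^2S_J\}=\{c\,S_J^{1/2}w:\ \|w\|\le1\}
\]
is compact and convex and contains $0$. Let $u_J$ be its point nearest to $u_*$
in Frobenius norm, and define
\[
\tau_J=\sigma_o+2R\,u_JYu_J^\dagger,\qquad e(J)=\|u_*-u_J\|_2^2\le1 .
\]

\emph{The projection acts as a contraction.}
The map $u\mapsto uu^\dagger$ is convex in the semidefinite order, and $u=0$ is
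strictly feasible because $S_J>0$. The Karush--Kuhn--Tucker conditions
therefore provide $\Lambda\ge0$ with
\[
u_*-u_J=\Lambda u_J,\qquad\Lambda\,(c^2S_J-u_Ju_J^\dagger)=0 .
\]
Thus $u_J=Gu_*$ with $G=(I+\Lambda)^{-1}$ and $0\le G\le I$. In particular,
$\|u_J\|_2\le1$ and $\tau_J=\sigma_o+G(\tau-\sigma_o)G$. Since
$(I-G)^2\le\Lambda^2$,
\[
\tr S_J(I-G)^2\le\tr S_J\Lambda^2=c^{-2}\|\Lambda u_J\|_2^2
=c^{-2}e(J)\le c^{-2}.
\]
By \eqref{eq:holder}, every state $\sigma\le S_J$ then satisfies
\begin{equation}\label{eq:fixed}
\|\sigma-G\sigma G\|_1\le2\|(I-G)\sigma^{1/2}\|_2\le2/c=\alpha/2 .
\end{equation}

\emph{Part (i).}
Split $u_J=[\,p\ \ q\,]$ into square blocks and take
$\omega=pp^\dagger\oplus qq^\dagger\oplus(1-\|u_J\|_2^2)$. This is a state, and
$z(\omega)=\tau_J$. As $pp^\dagger+qq^\dagger\le c^2S_J$ and $\tr S_J\le T+2$,
we have $\omega\le c^2(S_J\oplus S_J\oplus1)\le e^D\omega_1$.

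\emph{Part (ii).}
Suppose first that $i$ occurs in $J$. The matrix $G\tau G$ is positive with
trace at most $1$, so the second term of $\ell_i$ vanishes at it. Applying
\eqref{eq:fixed} to $\sigma_o$ and then to $\sigma_i$ gives
\begin{align*}
\ell_i(\tau_J)&\le\tr(\sigma_i-G\tau G)_++\alpha/2\\
&\le\tr\bigl(G(\sigma_i-\tau)G\bigr)_++\alpha
\le\Delta(\sigma_i,\tau)+\alpha .
\end{align*}
For general $i$, this bound holds for the list $J'=(J,i)$. Since
$u_J\in\cK_J\subseteq\cK_{J'}$, the Pythagorean inequality for projections onto
convex sets gives $\|u_J-u_{J'}\|_2^2\le e(J)-e(J')$. By \eqref{eq:holder},
$\|\tau_J-\tau_{J'}\|_1\le4R\sqrt{e(J)-e(J')}$. The claim follows because
$\ell_i$ is $1$-Lipschitz.
\end{proof}

We turn to the theorem. Choose $o$ with $r_o=r$, and put $R=2(r+\alpha)$ and
$\kappa=\alpha+\beta R$. Since $D\ge2$ and $\beta\le1/4$, \eqref{eq:T} gives
\begin{equation}\label{eq:kappa}
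\alpha+4R/\sqrt T+2R\sqrt{2D/T}\le\kappa,\qquad r+\kappa\le R .
\end{equation}

\emph{Step 1: some state $\tau^*$ has $\Delta(\sigma_i,\tau^*)\le r_i+\kappa$
for all $i$.}
By the minimax theorem it suffices to find, for each probability vector $\mu$,
a state $y$ with $\sum_i\mu_i(\Delta(\sigma_i,y)-r_i)\le\kappa$. Draw
$j_1,\dots,j_T,i_1,\dots,i_T$ independently from $\mu$. Let $\tau$ be a common
point of $B(\sigma_o,r_o)$ and the balls with these indices, chosen as a
function of the \emph{set} of indices drawn. Apply Lemma~\ref{lem:compress} to
$\tau$, and write $J_k=(j_1,\dots,j_k)$.

Fix $k<T$ and $t$. Exchanging $j_{k+1}$ and $i_t$ changes neither $\tau$ nor
the joint distribution of the indices. Hence
\[
\E[e(J_k)-e(J_k,i_t)]=\E[e(J_k)-e(J_{k+1})].
\]
Now let $k$ be uniform on $\{0,\dots,T-1\}$, independently of the indices. The
right-hand side telescopes to at most $1/T$. Lemma~\ref{lem:compress}(ii) and
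Jensen's inequality give, for every $t$,
\[
\E[\ell_{i_t}(\tau_{J_k})-r_{i_t}]\le\alpha+4R/\sqrt T .
\]
Run the algorithm on $o,R,J_k,i_1,\dots,i_T$. By Lemma~\ref{lem:compress}(i),
Lemma~\ref{lem:regret} applies to $\tau_{J_k}$ in every realization. With
\eqref{eq:round} and \eqref{eq:kappa} we obtain
\[
\frac1T\sum_{t=1}^T\E[\Delta(\sigma_{i_t},\hat z_t)-r_{i_t}]\le\kappa .
\]
The state $\hat z_t$ is a function of $J_k$ and $i_1,\dots,i_{t-1}$, so it is
independent of $i_t$. Thus some realization of some $\hat z_t$ can serve as
$y$.

\emph{Step 2: the core-set.}
By \eqref{eq:kappa} we have $\Delta(\sigma_o,\tau^*)\le R$, so
Lemma~\ref{lem:compress} applies to $\tau=\tau^*$. Start from the empty list,
and append an index $i$ as long as there is one with $e(J)-e(J,i)>1/T$. This
stops after fewer than $T$ steps. The final list $J$ satisfies
\[
\ell_i(\tau_J)-r_i\le\kappa+\alpha+4R/\sqrt T\qquad\text{for all } i.
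\]
Run the algorithm with this $J$, choosing each $i_t$ to maximize
$\ell_i(z_t)-r_i$. By Lemma~\ref{lem:regret} and \eqref{eq:kappa}, some $t$ has
\[
\max_i\,(\ell_i(z_t)-r_i)\le2\kappa=2\alpha+4\beta(r+\alpha)\le4\beta r+3\alpha .
\]
By \eqref{eq:round}, $z=\hat z_t$ is as required. \qed

\subsection{Proof of Proposition~\ref{prop:reduction}}\label{app:reduction}

Let $s=2T+1$ and $\cG=\{\alpha,2\alpha,\dots,\lceil1/\alpha\rceil\alpha\}$. Let
$\cZ$ be the set of all outputs of the algorithm of Section~\ref{sec:gibbs} on
inputs with $R=2(r+\alpha)$ for some $r\in\cG$. Then
$|\cZ|\le|\cG|\,M\,(M+1)^{2T}$.

Consider pairs $(j_1,q_1),\dots,(j_s,q_s)$ in $\{1,\dots,M\}\times\cG$,
repetitions allowed, such that the balls $B(\sigma_{j_k},q_k)$ have no common
point. By compactness of the set of states,
\[
0<\min_\tau\max_k\bigl(\Delta(\sigma_{j_k},\tau)-q_k\bigr)
=\min_\tau\max_{\mu,\tilde F}\sum_k
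\bigl(\tr\tilde F_k(\sigma_{j_k}-\tau)-\mu_kq_k\bigr),
\]
where $\mu$ is a probability vector and $0\le\tilde F_k\le\mu_kI$. Both domains
are convex and compact, and the objective is affine in $\tau$ and in
$(\mu,\tilde F)$. So one pair $(\mu,\tilde F)$ makes the sum positive for all
$\tau$. Put $F_k=\tilde F_k/\mu_k$, or $F_k=0$ if $\mu_k=0$. Then
\begin{equation}\label{eq:witness}
\text{for every state $\tau$ there is a $k$ with }
\tr F_k(\sigma_{j_k}-\tau)>q_k .
\end{equation}
Let $\cF$ consist of $0$ and of these tests, for all such choices of pairs.
Then $|\cF|\le s(M|\cG|)^s+1$, which proves the size bound.

Given $\rho$, let $r_i$ be the smallest element of $\cG$ with
$r_i\ge W_i(\rho)$, so that $r_i\le W_i(\rho)+\alpha$. Any $s$ or fewer of the
balls $B(\sigma_i,r_i)$ have a common point. Otherwise \eqref{eq:witness} with
$\tau=\rho$ would give $W_i(\rho)>r_i$ for one of them. By
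Theorem~\ref{thm:helly}, some $z\in\cZ$ satisfies, for all $i$,
\[
\Delta(\sigma_i,z)\le(1+\gamma)r_i+3\alpha\le(1+\gamma)W_i(\rho)+5\alpha .
\]
Since $5\alpha=\varepsilon/2$, the proof is complete. \qed

\subsection{Proof of Theorem~\ref{thm:select}}\label{app:select}

Let $\psi$ be a purification of $\rho$. It is used only in the analysis, and
the operators of Section~\ref{sec:search} act as the identity on the purifying
systems. Put $Q=I-|\psi\rangle\langle\psi|$, let $Q_k$ be $Q$ acting on the
$k$th purified copy, and let $N=\sum_{k=1}^nQ_k$. Set $h=n\lambda\xi/8$, and let
$\Pi$ be the spectral projector of $N$ for $[0,h]$. Then
\[
I-\Pi\le N/h,\qquad\Pi\psi^{\otimes n}=\psi^{\otimes n}.
\]
We first show that, on the range of $\Pi$, $U_a$ separates good from bad
candidates.

\begin{lemma}\label{lem:separate}
If $v(a)>\xi$, then $\|\Pi U_a\Pi\|\le|\cB|\,e^{-2h}$. If $v(a)\le0$, then
$\|\Pi U_a^{-1}\Pi\|\le|\cI|\,e^{-2h}$.
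\end{lemma}

\begin{proof}
Let $O$ be one of the observables and $\bar O=O-\tr\rho O$. Then
$\|\bar O\|\le2$ and $\langle\psi,\bar O\psi\rangle=0$. Let $x=\pm\lambda$, so
that $e^{x\bar O}\le I+x\bar O+4\lambda^2I$. For a unit vector $y$, put
$t=\|Qy\|$ and $y'=e^{-Q/2}y$. We have $\|y'\|^2\le1-t^2/2$ and
$|\langle y',\bar Oy'\rangle|\le4e^{-1/2}t+2e^{-1}t^2\le4t$. Therefore
\[
\langle y',e^{x\bar O}y'\rangle\le1-t^2/2+4\lambda t+4\lambda^2
\le1+12\lambda^2 .
\]
Taking tensor powers gives
$\|e^{-N/2}(e^{x\bar O})^{\otimes n}e^{-N/2}\|\le e^{12n\lambda^2}\le e^h$.
Since $\|e^{N/2}\Pi\|^2\le e^h$, it follows that
$\|\Pi(e^{x\bar O})^{\otimes n}\Pi\|\le e^{2h}$. As $n\lambda\xi/2=4h$, we
conclude that $\|\Pi E_{aib}\Pi\|\le e^{-2h}$ if $\tr\rho O_{aib}>\xi$, and
that $\|\Pi E_{aib}^{-1}\Pi\|\le e^{-2h}$ if $\tr\rho O_{aib}\le0$.

If $v(a)>\xi$, some $i$ has $\tr\rho O_{aib}>\xi$ for all $b$, and
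$U_a\le\sum_bE_{aib}$ for this $i$. If $v(a)\le0$, each $i$ has a $b(i)$ with
$\tr\rho O_{aib(i)}\le0$, and $U_a^{-1}\le\sum_iE_{aib(i)}^{-1}$.
\end{proof}

\begin{lemma}\label{lem:stable}
For all $a$ and $k$ we can write $H_a=(I+\Theta)H'$, where $H'$ commutes with
$Q_k$ and $\|\Theta\|\le3\lambda$.
\end{lemma}

\begin{proof}
In each $E_{aib}$, replace the $k$th tensor factor by the scalar
$e^{-\lambda(x_0-\xi/2)}$, where $x_0$ is the midpoint of the smallest interval
containing the spectrum of $O_{aib}$. Let $U'$ be built from these operators as
in \eqref{eq:U}, and write $U=U_a$. Then $U'$ acts trivially on the $k$th copy.
Sums preserve the semidefinite order and inverses reverse it, so
\[
e^{-\lambda}U'\le U\le e^{\lambda}U' .
\]
The L\"owner--Heinz inequality, applied to these operators or to their
inverses, gives $U^{2x}\le e^{\lambda}(U')^{2x}$ for real $|x|\le1/2$. Imaginary
powers are unitary. Hence the entire function
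$\Phi(\zeta)=U^\zeta(U')^{-\zeta}$ satisfies $\|\Phi(\zeta)\|\le e^{\lambda/2}$
for $|\zeta|\le1/2$.

For a unit vector $y$, the function $f(\zeta)=\langle y,\Phi(\zeta)y\rangle-1$
vanishes at $0$ and has real part at most $e^{\lambda/2}-1$ on this disc. The
Borel--Carath\'eodory inequality gives $|f(1/4)|\le2(e^{\lambda/2}-1)$. The norm
of an operator is at most twice its numerical radius, so
$\|\Phi(1/4)-I\|\le4(e^{\lambda/2}-1)\le3\lambda$. Take $H'=(U')^{1/4}$ and
$\Theta=\Phi(1/4)-I$.
\end{proof}

For a vector $\varphi$, not necessarily normalized, write
$N[\varphi]=\langle\varphi,N\varphi\rangle$. The next lemma charges the damage
done by one instrument to the probability that it stops the search.

\begin{lemma}\label{lem:damage}
For all $a$ and $\varphi$,
\[
N[V_{a,0}\varphi]+\tfrac14N[V_{a,1}\varphi]+N[V_{a,2}\varphi]
\le N[\varphi]+180\,n\lambda^2\,\|V_{a,1}\varphi\|^2 .
\]
\end{lemma}

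\begin{proof}
Drop the subscript $a$ and let $\chi=V_0\varphi$. Then
$\varphi=\chi+H^2\chi$, $V_1\varphi=\sqrt2H\chi$ and $V_2\varphi=H^2\chi$. For
each $k$,
\begin{equation}\label{eq:expand}
\|Q_k\varphi\|^2=\|Q_kV_0\varphi\|^2+\|Q_kV_2\varphi\|^2
+2\operatorname{Re}\langle HQ_k\chi,H\chi\rangle .
\end{equation}
Take $H'$ and $\Theta$ from Lemma~\ref{lem:stable}, and put $y=H'\chi$ and
$\theta=3\lambda\le1/2$. Then $H\chi=(I+\Theta)y$ and
$HQ_k\chi=(I+\Theta)Q_ky$, while
$\|(I+\Theta)^\dagger(I+\Theta)-I\|\le3\theta$. Thus
\[
2\operatorname{Re}\langle HQ_k\chi,H\chi\rangle
\ge2\|Q_ky\|^2-6\theta\|Q_ky\|\,\|y\|\ge\|Q_ky\|^2-9\theta^2\|y\|^2 .
\]
We also have $\|Q_kH\chi\|^2\le2\|Q_ky\|^2+2\theta^2\|y\|^2$ and
$\|y\|\le2\|H\chi\|$. Consequently
\begin{align*}
2\operatorname{Re}\langle HQ_k\chi,H\chi\rangle
&\ge\tfrac12\|Q_kH\chi\|^2-40\,\theta^2\|H\chi\|^2\\
&=\tfrac14\|Q_kV_1\varphi\|^2-180\,\lambda^2\|V_1\varphi\|^2 .
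\end{align*}
Insert this in \eqref{eq:expand} and sum over $k$.
\end{proof}

Now take the smallest $n$ for which $h\ge\log(200Km/\delta)$. The $m$ rounds use
at most $2mn=O(\varepsilon^{-2}\log(K/\delta)\log(1/\delta))$ copies.

The functional calculus gives $V_{a,0}^2\le U_a^{-1}$, $V_{a,1}^2\le2H_a^2$ and
$V_{a,2}^2\le H_a^2$. By Cauchy--Schwarz,
$\|\Pi H_a^2\Pi\|\le\|\Pi U_a\Pi\|^{1/2}$. For Hermitian $V$ we have
$\|\Pi V\|^2=\|V\Pi\|^2=\|\Pi V^2\Pi\|$, so Lemma~\ref{lem:separate} yields
\begin{align}
\|\Pi V_{a,1}\|^2+\|\Pi V_{a,2}\|^2&\le3|\cB|e^{-h}
&&\text{if } v(a)>\xi,\label{eq:bad}\\
\|\Pi V_{a,0}\|^2&\le|\cI|e^{-h}&&\text{if } v(a)\le0.\label{eq:good}
\end{align}

\emph{The search.}
Number the candidates $1,\dots,|\cA|$. Put $\varphi_0=\psi^{\otimes n}$ and
$\varphi_a=V_{a,0}\varphi_{a-1}$. The search stops at $a$ with probability
$\sum_{j=1}^2\|V_{a,j}\varphi_{a-1}\|^2$, and these probabilities sum to at
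most $1$. Since $N[\varphi_0]=0$, summing Lemma~\ref{lem:damage} over the steps
gives
\[
\max_aN[\varphi_a]\le180\,n\lambda^2,\qquad
\sum_a\sum_{j=1}^2N[V_{a,j}\varphi_{a-1}]\le720\,n\lambda^2 .
\]
Every vector satisfies $\|\varphi\|^2\le\|\Pi\varphi\|^2+N[\varphi]/h$. By
\eqref{eq:bad}, the probability of stopping at some $a$ with $v(a)>\xi$ is
therefore at most $3Ke^{-h}+720\,n\lambda^2/h$. Let $a^*$ satisfy $v(a^*)\le0$.
The probability of never stopping is at most $\|\varphi_{a^*}\|^2$, which by
\eqref{eq:good} is at most $Ke^{-h}+180\,n\lambda^2/h$. As
$900\,n\lambda^2/h=7200\lambda/\xi=0.072$ and $4Ke^{-h}\le0.02$, the search
returns an $a$ with $v(a)\le\xi$ with probability at least $0.9$.

\emph{The check.}
A fresh batch lies in the range of $\Pi$. We apply \eqref{eq:bad} and
\eqref{eq:good} to the shifted observables. A candidate with $v(a)\le\xi$ is
rejected with probability at most $Ke^{-h}\le0.01$, and a candidate with
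$v(a)>2\xi=\varepsilon$ is accepted with probability at most $3Ke^{-h}$. So each
round accepts some candidate with probability at least $1-1/e$, and all $m$
rounds fail to accept with probability at most $e^{-m}\le\delta/2$. The
probability of ever accepting an $a$ with $v(a)>\varepsilon$ is at most
$3Kme^{-h}\le\delta/2$. \qed

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:net}}
\label{app:main}

Take $\cZ$ and $\cF$ from Proposition~\ref{prop:reduction}. For $z\in\cZ$,
$1\le i\le M$ and $F\in\cF$, let
\[
O_{ziF}=(1+\gamma)F+\bigl(\Delta(\sigma_i,z)-(1+\gamma)\tr F\sigma_i
-\varepsilon/2\bigr)I .
\]
The spectrum of this matrix lies in an interval of length $2$, and
\[
v(z)=\max_i\bigl(\Delta(\sigma_i,z)-(1+\gamma)W_i(\rho)\bigr)-\varepsilon/2 .
\]
Proposition~\ref{prop:reduction} says that $\min_zv(z)\le0$ for every $\rho$.
Theorem~\ref{thm:select}, with accuracy $\varepsilon/2$, returns with
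probability at least $1-\delta$ a state $\hat\rho\in\cZ$ with
$v(\hat\rho)\le\varepsilon/2$. Since $W_i(\rho)\le\Delta(\sigma_i,\rho)$, this
implies \eqref{eq:all}. Here $\log K=O(T\log(M/\varepsilon))$ and
$T=O(\gamma^{-2}\log(1/(\gamma\varepsilon)))$, which gives \eqref{eq:n}.

For part (i), take $i$ with $\Delta(\sigma_i,\rho)=\OPT$ and use the triangle
inequality. For part (ii), apply part (i) with both $\gamma$ and the accuracy
equal to $\varepsilon/2$, and use $\OPT\le1$. For the corollary, apply part (i)
to the centers of the $M$ balls. One of them is within
$\inf_{\sigma\in\mathcal M}\Delta(\sigma,\rho)+\varepsilon$ of $\rho$, and
$(2+\gamma)\varepsilon+\varepsilon\le4\varepsilon$. \qed

\end{document}
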